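\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\mat}[1]{\mathbf{#1}}
\newcommand{\prb}[1]{\textup{\textsc{#1}}}
\newcommand{\NP}{\textup{\textsf{NP}}}
\newcommand{\RP}{\textup{\textsf{RP}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\title{Between Sampling and Determinant Maximization:\\
The Computational Threshold Is at Exponent Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
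Given an $n\times n$ positive semi-definite matrix $\mat A$ and an exponent $p>0$, consider the distribution that gives a set $S$ probability proportional to $\det(\mat A_S)^p$. At $p=1$ this is a determinantal point process, which is easy to normalize and to sample. As $p\to\infty$ it concentrates on the optimal solutions of \prb{Determinant Maximization}, which is hard to approximate. It has been open where tractability ends: the normalizing constant was known to be inapproximable only for $p\ge 10^{10^{13}}$ (Ohsaka, J.~Artif.~Intell.~Res., 2022).

We prove that the threshold is exactly $p=2$, with or without a size constraint $|S|=k$. For every $p>2$, it is \NP-hard to approximate the normalizing constant within a factor of $2^{\beta n}$ for some $\beta=\beta(p)>0$, and approximate sampling is impossible unless $\NP=\RP$. This holds even for matrices with a bounded condition number and a bounded number of nonzero entries per row. For every $p\le2$, the Metropolis walk that exchanges one element at a time has spectral gap at least $n^{-5}$ on every positive definite matrix, which gives a sampler and an FPRAS. Finally, above the threshold we give an approximation scheme that runs in $\rme^{(p-2)k}$ times a polynomial, so approximate counting and sampling are fixed-parameter tractable in $k$ at every finite exponent.
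\end{abstract}

\section{Introduction}

\subsection{Background}
Let $\mat A$ be an $n\times n$ positive semi-definite matrix, and let $\mat A_S$ be its principal submatrix indexed by $S$. This paper is about the sums
\[
 Z_p(\mat A)\triangleq\sum_{S\subseteq[n]}\det(\mat A_S)^p
 \qquad\text{and}\qquad
 Z_p(\mat A,k)\triangleq\sum_{S\in\binom{[n]}{k}}\det(\mat A_S)^p
\]
and the distributions that they normalize, called \emph{exponentiated determinantal point processes} (E-DPPs) \cite{MSJ18}. If $\mat A$ is the Gram matrix of $n$ feature vectors, then $\det(\mat A_S)$ is the squared volume spanned by those in $S$. An E-DPP therefore favors diverse sets, and $p$ controls how strongly.

This family joins two well-studied problems. At $p=1$ we have an ordinary determinantal point process (DPP), for which counting and sampling reduce to linear algebra \cite{KT12}. At the other end, $Z_p(\mat A,k)^{1/p}$ converges as $p\to\infty$ to $\max_{|S|=k}\det(\mat A_S)$, the value of \prb{Determinant Maximization}. That problem can be approximated within $\rme^k$ \cite{Nik15}, but it is \NP-hard to approximate within $2^{ck}$ for some $c>0$ \cite{CM13}. Ohsaka \cite{Ohs22b} showed that its hardness survives natural restrictions. It is \textsf{W}[1]-hard on arrowhead matrices and with respect to the rank, and under the Parameterized Inapproximability Hypothesis it is \textsf{W}[1]-hard to approximate within $2^{c\sqrt k}$.

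Those results restrict the matrix or relax the running time. One can instead soften the objective and ask how close an efficient sampler can come to maximization, that is, how large $p$ can be. Kulesza and Taskar \cite[Section~7.2]{KT12} posed the computation of $Z_p$ as an open problem, and Ohsaka \cite[Question~Q3]{Ohs22a} asked for which $p$ it is inapproximable. A fully polynomial-time randomized approximation scheme (FPRAS) is known for $p\le1$ \cite{ALOV19} and, by recent work of Chen and Liu \cite{CL26}, for $p=2$. Inapproximability of $Z_p(\mat A)$ is known for $p\ge10^{10^{13}}$ \cite{Ohs22a}. The proof of the latter compares the sum with its largest term, which is informative only when $p$ is large.

\subsection{Our Results}
We determine the answer for every exponent: \emph{assuming $\NP\ne\RP$, E-DPPs admit efficient approximate counting and sampling if and only if $p\le2$.}

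Our main result is hardness for every $p>2$ (Theorem~\ref{thm:hard}). The inapproximability factor is exponential in $n$, and the hard matrices are sparse and well conditioned. The number $2$ comes from the following calculation. Take two orthonormal bases of $\R^d$ in random relative position, and choose $d$ of the $2d$ vectors. There are $\binom dt^2$ ways to take exactly $t$ from the second basis, and their average squared volume is $\binom dt^{-1}$. Their total weight is therefore about
\[
 \binom dt^{2-p}.
\]
For $p>2$, almost all the weight lies on the two bases themselves, so the configuration stores one bit. We couple such bits by replacing two vectors with their sum, and thereby encode \prb{Independent Set}. The same construction shows that $\sum_S\det(\mat A_S)^{p}\det(\mat B_S)$ is inapproximable for every $p>1$ (Theorem~\ref{thm:product}), whereas $p=1$ admits an FPRAS \cite{CL26}.

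We next show that the simplest local algorithm succeeds all the way up to the threshold. For $0<p\le2$, the exchange walk has spectral gap at least $n^{-5}$, regardless of the entries of $\mat A$ (Theorem~\ref{thm:mix}). For every $p>2$ its gap can be exponentially small (Observation~\ref{obs:slow}).

Lastly, we consider the parameter $k$. For $p>2$ we compute a $(1+\varepsilon)$-approximation of $Z_p(\mat A,k)$ in time $\rme^{(p-2)k}$ times a polynomial, and an $O(\rme^{(p-2)k})$-approximation in polynomial time (Theorem~\ref{thm:fpt}). Thus the parameterized inapproximability in \cite{Ohs22b} has no counterpart at any fixed finite exponent. The factor $\rme^{(p-2)k}$ equals $1$ at the threshold, and its $p$th root tends to Nikolov's factor $\rme^k$ as $p\to\infty$.

\subsection{More Related Work}
The closest algorithmic results are the approximation schemes for common bases of two matroids by OpenAI \cite{OAI26} and by Chen and Liu \cite{CL26}. The latter includes an FPRAS for $\sum_S\det(\mat A_S)\det(\mat B_S)$ \cite[Corollary~C.13]{CL26}, and hence for $Z_2(\mat A)$. An FPRAS for $1<p<2$ may well follow from these frameworks too. What Section~\ref{sec:mix} adds is that the unmodified exchange walk mixes rapidly, with no auxiliary states, annealing, or learned weights. The flow in Lemma~\ref{lem:flow} adapts the single-defect transport argument of \cite{OAI26}, and it plays the role of the fractional matchings of Feder and Mihail \cite{FM92}. Rapid mixing was previously known for $p=1$ \cite{AOR16} and $p\le 1$ \cite{ALOV19}. The bounds of \cite{MSJ18} for other exponents depend on the eigenvalues of $\mat A$.

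Exact computation of sums of powers of principal minors is studied in \cite{Gur05,OM20}, and exponential-factor approximation in \cite{AO17,Ohs22a}. Section~\ref{sec:fpt} builds on the convex relaxations of \cite{Nik15,NS16} and on the entropy method of \cite{AOV21}; see \cite{BLSX26} for recent progress on such relaxations.

The best-known computational threshold in counting is that of the hard-core model \cite{Wei06,Sly10}. The use of a two-phase gadget follows \cite{DFJ02,Sly10}, and the use of a large activity to recover a maximum independent set follows \cite{LV99}. Sums of powers of principal minors also appear in physics as R\'enyi entropies \cite{NRR24}. For $p\ne1$, the R\'enyi entropy of order $p$ of a DPP is $(\ln Z_p(\mat A)-p\ln\det(\mat I+\mat A))/(1-p)$. By our results it can be estimated to any additive error $\varepsilon$ when $p\le2$, while additive error $cn$ is \NP-hard for some $c>0$ when $p>2$.

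\section{Preliminaries}

\subsection{Notations and Definitions}
We write $S+i$ and $S-i$ for adding and removing an element, and $\mat 1_S$ for the indicator vector of $S$. For a vector $x$, let $x^S\triangleq\prod_{i\in S}x_i$ and $x(S)\triangleq\sum_{i\in S}x_i$. The submatrix of $\mat U$ with rows $I$ and columns $J$ is $\mat U_{I,J}$, and $\mat V[S]$ consists of the columns of $\mat V$ in $S$. The empty determinant is $1$.

A \emph{$\rho$-approximation} of $Z$ is a number in $[Z/\rho,Z]$. An \emph{FPRAS} returns a $(1+\varepsilon)$-approximation with probability at least $3/4$ in time $\poly(|\mat A|,1/\varepsilon)$, where $|\mat A|$ is the bit length of the input. The exponent $p$ is a fixed rational number, and hidden constants may depend on it. Our algorithms evaluate powers and logarithms to polynomially many bits, and we suppress the exponentially small rounding errors.

If a lazy reversible Markov chain has stationary distribution $\mu$ and transition matrix $\mat K$, its \emph{spectral gap} is the largest $\kappa$ such that
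\[
 \kappa\Var_\mu(g)\le\sum_{\{S,S'\}}\mu(S)\mat K(S,S')\,(g(S)-g(S'))^2
 \quad\text{for all } g.
\]
Started from $S_0$, the chain is within total variation distance $\varepsilon$ of $\mu$ after $\lceil\kappa^{-1}\ln\frac1{\varepsilon\mu(S_0)}\rceil$ steps \cite{LP17}.

\subsection{Lorentzian Polynomials}
A homogeneous polynomial with nonnegative coefficients is \emph{Lorentzian} if it and all its iterated derivatives in nonnegative directions are either zero or log-concave on the positive orthant. We use the following known facts in Sections~\ref{sec:mix} and~\ref{sec:fpt}.

\begin{lemma}[Br\"and\'en and Huh \cite{BH20}]\label{lem:lor}
The Lorentzian property is preserved by products, by derivatives in nonnegative directions, by substituting nonnegative linear forms for the variables, and by taking the multi-affine part. The Hessian of a quadratic Lorentzian polynomial has at most one positive eigenvalue.
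\end{lemma}

Call a function $\psi\colon\binom{[n]}k\to\R_{>0}$ \emph{bi-Lorentzian} if both $\sum_S\psi(S)x^S$ and $\sum_S\psi(S)y^{[n]\setminus S}$ are Lorentzian. This property passes to the restriction of $\psi$ to the sets that contain a given element, or to those that avoid it: we differentiate one polynomial and set a variable to zero in the other.

\begin{lemma}[\cite{BBL09,ALOV19}]\label{lem:bilor}
If $\mat A$ is positive definite and $0<\theta\le1$, then $\psi(S)=\det(\mat A_S)^\theta$ is bi-Lorentzian on $\binom{[n]}k$.
\end{lemma}
\begin{proof}
The polynomial $\sum_{|S|=k}\det(\mat A_S)x^S$ is real stable \cite{BBL09}, hence Lorentzian \cite{BH20}. Raising the coefficients of a multi-affine Lorentzian polynomial to a power $\theta\in(0,1]$ preserves the property \cite[Theorem~1.7]{ALOV19}. For the second polynomial, use $\det(\mat A_S)=\det(\mat A)\det((\mat A^{-1})_{[n]\setminus S})$.
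\end{proof}

\section{\NP-hardness for Every Exponent Greater Than Two}\label{sec:hard}

Call a rational symmetric matrix \emph{$K$-bounded} if each row has at most $K$ nonzero entries and all eigenvalues lie in $[1/K,K]$.

\begin{theorem}\label{thm:hard}
For every $p>2$ there are constants $\beta,K>0$ such that the following hold on $K$-bounded $n\times n$ matrices $\mat A$.
\begin{enumerate}
\item It is \NP-hard to approximate $Z_p(\mat A)$, and also $Z_p(\mat A,k)$, within a factor of $2^{\beta n}$.
\item Unless $\NP=\RP$, no randomized polynomial-time algorithm samples from the E-DPP within total variation distance $1/3$, with or without the size constraint.
\end{enumerate}
\end{theorem}

We reduce from \prb{Independent Set}. The following form of its APX-hardness uses the fact that the optimum is at least $N/4$.

\begin{theorem}[\cite{BF99,AK00}]\label{thm:is}
There is a constant $\gamma>0$ such that it is \NP-hard to estimate, within additive error $\gamma N$, the independence number of an $N$-vertex graph of maximum degree at most $3$.
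\end{theorem}

\subsection{A Gadget Made of Two Orthonormal Bases}
Let $\mat U$ be a $d\times d$ orthogonal matrix with columns $u_1,\dots,u_d$, and let $e_1,\dots,e_d$ be the standard basis. Any $d$ columns of $[\,\mat I\ \ \mat U\,]$ have the form
\begin{equation}\label{eq:choice}
 \{e_i:i\notin I\}\cup\{u_j:j\in J\}\qquad\text{with } |I|=|J|=t,
\end{equation}
and their determinant is $\pm\det(\mat U_{I,J})$. It is $\pm1$ when $t=0$ or $t=d$. We show that all other choices together can be made negligible.

\begin{lemma}\label{lem:moment}
Let $p>0$, $m=\lceil p\rceil$, $|I|=|J|=t\in[d-1]$, and $t'=\min\{t,d-t\}$. If $\mat U$ is a Haar-random orthogonal matrix, then
\[
 \E\,|\det(\mat U_{I,J})|^{2p}\le(t'+1)^{2mp}\binom dt^{-p}.
\]
\end{lemma}
\begin{proof}
Complementary minors of an orthogonal matrix have the same absolute value. By this and symmetry, we may assume $t=t'$ and $I=J=[t]$.

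Let $\mat G=\mat Q\mat R$ be the Gram--Schmidt factorization of a $d\times t$ standard Gaussian matrix. Then $\mat Q$ is distributed as the first $t$ columns of $\mat U$ and is independent of $\mat R$. Also, $\det(\mat R)^2$ is a product of independent chi-squared variables with $d-t+1,\dots,d$ degrees of freedom. The top $t\times t$ blocks satisfy $\mat G'=\mat Q'\mat R$, and $\det(\mat G')^2$ is likewise a product of independent chi-squared variables with $1,\dots,t$ degrees of freedom. The $m$th moment of $\chi^2_j$ is $\prod_{l=0}^{m-1}(j+2l)$. Therefore
\[
 \E\det(\mat Q')^{2m}
 =\frac{\E\det(\mat G')^{2m}}{\E\det(\mat R)^{2m}}
 \le\prod_{j=1}^t\Bigl(\frac{j+2m}{d-t+j}\Bigr)^m
 =\binom{t+2m}{t}^m\binom dt^{-m}.
\]
Since $\binom{t+2m}{t}\le(t+1)^{2m}$ and $p\le m$, Jensen's inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem:gadget}
For every $p>2$ and $\delta>0$, there are $d\ge4$ and a rational orthogonal $d\times d$ matrix $\mat U$ such that
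\[
 \sum_{t=1}^{d-1}\ \sum_{|I|=|J|=t}|\det(\mat U_{I,J})|^{2p}<\delta.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:moment}, the expectation of the sum over a Haar-random $\mat U$ is at most
\[
 2\sum_{1\le t\le d/2}(t+1)^{2mp}\binom dt^{2-p}.
\]
For fixed $t$, the summand tends to $0$ as $d\to\infty$. Since $\binom dt\ge2^t$ for $t\le d/2$, it is bounded by the summable sequence $(t+1)^{2mp}2^{-(p-2)t}$. By dominated convergence the expectation tends to $0$, so some orthogonal matrix satisfies the inequality. Rational orthogonal matrices are dense in the orthogonal group, as one sees by writing a matrix as a product of reflections and approximating their normals by rational vectors. The lemma follows by continuity.
\end{proof}

\subsection{Reduction from \prb{Independent Set} and Proof of Theorem~\ref{thm:hard}}
Put $C\triangleq2^{3p+2}\rme^{2p}$. Choose an integer $L\ge2$ such that $\lambda\triangleq L^{2p}$ satisfies $\lambda^\gamma\ge2C$. Take $d$ and $\mat U$ from Lemma~\ref{lem:gadget} with $\delta=\lambda^{-2}$. These objects depend only on $p$, so the reduction below is deterministic.

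Let $G=([N],E)$ have maximum degree at most $3$ and independence number $\alpha$. Let $\mat W$ be the block-diagonal matrix with one copy of $[\,\mat I\ \ \mat U\,]$ for each vertex. Denote the columns in the block of $v$ by $e_{v,i}$ and $u_{v,i}$ for $i\in[d]$. At each vertex, number the incident edges by distinct elements of $\{1,2,3\}$. For each edge $vw$, numbered $i$ at $v$ and $j$ at $w$,
\[
 \text{replace the two columns } e_{v,i},\ e_{w,j}\ \text{ by the single \emph{merged} column } e_{v,i}+e_{w,j}.
\]
The result is a matrix $\mat V$ with $k\triangleq dN$ rows and $n\triangleq2dN-|E|$ columns.

The columns $e_{v,d}$ are never merged; call them \emph{marked}. Let $h(S)$ be the number of marked columns in $S$. For $r\ge1$, let $\mat D_r$ be the diagonal matrix with entry $r$ at the marked columns and $1$ elsewhere, and put $\mat A_r\triangleq\mat D_r\mat V^\top\mat V\mat D_r$. Then
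\[
 Z_p(\mat A_r,k)=\sum_{|S|=k}r^{2p\,h(S)}\,|\det\mat V[S]|^{2p}.
\]

\begin{lemma}\label{lem:reduction}
For $1\le r\le L^2$, we have $r^{2p\alpha}\le Z_p(\mat A_r,k)\le2^{(3p+2)N}r^{2p\alpha}$.
\end{lemma}
\begin{proof}
A \emph{lift} of $S$ is a set of columns of $\mat W$ obtained by replacing each merged column in $S$ by one of its two summands. By multilinearity,
\[
 \det\mat V[S]=\sum_{S'\text{ a lift of }S}\pm\det\mat W[S'].
\]
A term is nonzero only if $S'$ has exactly $d$ columns in every block, in which case it factors over the blocks.

For the lower bound, let $X$ be a maximum independent set. Let $S$ consist of the $d$ columns of $\mat V$ that involve $e_{v,1},\dots,e_{v,d}$ for each $v\in X$, together with $u_{v,1},\dots,u_{v,d}$ for each $v\notin X$. These $k$ columns are distinct because $X$ is independent. The blocks outside $X$ are already full, so the only nonzero term sends each merged column to its endpoint in $X$. Hence $|\det\mat V[S]|=1$ and $h(S)=\alpha$.

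For the upper bound, observe that $S$ has at most $2^{|E|}\le 2^{3N/2}$ lifts and is determined by any one of them. By convexity,
\[
 Z_p(\mat A_r,k)\le2^{3pN}\sum_{S'}r^{2p\,h(S')}|\det\mat W[S']|^{2p},
\]
where $S'$ ranges over all lifts of $k$-sets. Let $X(S')$ be the set of vertices $v$ at which $S'$ consists of $e_{v,1},\dots,e_{v,d}$. No lift contains both summands of a merged column, so $X(S')$ is independent.

Fix $X=X(S')$ and sum over the choices \eqref{eq:choice} in each block. A vertex of $X$ contributes the factor $r^{2p}$. By Lemma~\ref{lem:gadget}, any other vertex contributes at most $1+r^{2p}\delta\le2$. The total for $X$ is thus at most $2^Nr^{2p\alpha}$, and there are at most $2^N$ sets $X$.
\end{proof}

The next lemma lets us remove the size constraint and make the matrix well conditioned.

\begin{lemma}\label{lem:pad}
Let $p\ge1$ and $M>0$. Let $\mat A=\mat Y^\top\mat Y$ for a $k\times n$ matrix $\mat Y$ with $\mat Y\mat Y^\top\succeq\mat I$. Then
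\[
 Z_p(M\mat A+M^{-1}\mat I)\le(1+M^{-1})^{2pn}M^{pk}Z_p(\mat A,k).
\]
\end{lemma}
\begin{proof}
Write $\eta=M^{-1}$. We have $\det(M\mat A_S+\eta\mat I)=\sum_{T\subseteq S}\eta^{|S\setminus T|}\det(M\mat A_T)$, and the coefficients sum to at most $(1+\eta)^n$. By Jensen's inequality,
\[
 \det(M\mat A_S+\eta\mat I)^p\le(1+\eta)^{(p-1)n}\sum_{T\subseteq S}\eta^{|S\setminus T|}\det(M\mat A_T)^p.
\]
Summing over $S$ gives $Z_p(M\mat A+\eta\mat I)\le(1+\eta)^{pn}Z_p(M\mat A)$.

Sets of size greater than $k$ contribute nothing to $Z_p(M\mat A)$. Let $|T|=k-t$ and $\det(\mat A_T)>0$. Let the rows of $\mat\Pi$ be an orthonormal basis of the orthogonal complement of the columns of $\mat Y[T]$. The Cauchy--Binet formula gives
\[
 \sum_{S\supseteq T,\ |S|=k}\det(\mat A_S)=\det(\mat A_T)\det(\mat\Pi\mat Y\mat Y^\top\mat\Pi^\top)\ge\det(\mat A_T).
\]
Hence $\det(\mat A_T)^p\le\binom nt^{p-1}\sum_{S\supseteq T,\,|S|=k}\det(\mat A_S)^p$. Each $S$ contains at most $\binom nt$ such sets $T$, so $Z_p(\mat A,k-t)\le\binom nt^pZ_p(\mat A,k)$. Finally,
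\[
 Z_p(M\mat A)\le M^{pk}Z_p(\mat A,k)\sum_t\Bigl(\binom nt\eta^t\Bigr)^p\le(1+\eta)^{pn}M^{pk}Z_p(\mat A,k).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $M\triangleq2d$, so that $n\le MN$, and define
\[
 \mat B_r\triangleq\mat D_r\bigl(M\mat V^\top\mat V+M^{-1}L^{-4}\mat I\bigr)\mat D_r .
\]
The reduction outputs $\mat B_L$. Each column of $\mat V$ meets at most two blocks, and each block meets $2d$ columns. So $\mat B_L$ has at most $4d$ nonzero entries per row. Its entries are bounded by a constant, and its eigenvalues are at least $M^{-1}L^{-4}$. It is therefore $K$-bounded for a constant $K$.

For $1\le r\le L^2$ we have $M\mat A_r\preceq\mat B_r\preceq M\mat A_r+M^{-1}\mat I$, and principal minors are monotone in this order. Lemma~\ref{lem:pad} applies to $\mat Y=\mat V\mat D_r$, because the columns $u_{v,i}$ form an orthonormal basis. Together with Lemma~\ref{lem:reduction}, it yields
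\begin{equation}\label{eq:sandwich}
 M^{pk}r^{2p\alpha}\le Z_p(\mat B_r,k)\le Z_p(\mat B_r)\le C^NM^{pk}r^{2p\alpha}.
\end{equation}
Let $Z(r)$ denote either of the two middle quantities.

Put $\beta\triangleq1/M$. If $\widehat Z$ is a $2^{\beta n}$-approximation of $Z(L)$, then
$2^{-N}\lambda^\alpha\le\widehat Z/M^{pk}\le C^N\lambda^\alpha$.
Since $\lambda^\gamma\ge2C$, the number $\log_\lambda(\widehat Z/M^{pk})$ is within $\gamma N$ of $\alpha$. The first statement follows from Theorem~\ref{thm:is}.

Now let $S$ be drawn from the E-DPP normalized by $Z(L)$. By \eqref{eq:sandwich},
\[
 \E\,\lambda^{h(S)-\alpha}=\lambda^{-\alpha}\frac{Z(L^2)}{Z(L)}\le C^N
 \qquad\text{and}\qquad
 \E\,\lambda^{\alpha-h(S)}=\lambda^{\alpha}\frac{Z(1)}{Z(L)}\le C^N.
\]
Markov's inequality gives $\Pr[\,|h(S)-\alpha|>\gamma N\,]\le2^{1-N}$. A sampler with error $1/3$ would thus estimate $\alpha$ within $\gamma N$ with probability at least $0.6$ for all $N\ge5$. This implies $\NP\subseteq\textsf{BPP}$, and hence $\NP=\RP$.
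\end{proof}

\subsection{Note on Products of Two DPPs}
When a second determinant is present, the same reduction works for every exponent above one.

\begin{theorem}\label{thm:product}
For every $p>1$ there is $\beta>0$ such that, given rational positive semi-definite $n\times n$ matrices $\mat A$ and $\mat B$, it is \NP-hard to approximate $\sum_{S\subseteq[n]}\det(\mat A_S)^p\det(\mat B_S)$ within a factor of $2^{\beta n}$.
\end{theorem}
\begin{proof}
In the reduction above, let $\mat B$ be block diagonal, with an all-ones $2\times2$ block on $\{e_{v,i},u_{v,i}\}$ for each $v$ and each $i\ge4$, and the identity elsewhere. Then $\det(\mat B_S)=0$ if $S$ contains one of these pairs, and $\det(\mat B_S)=1$ otherwise.

Only the choices \eqref{eq:choice} with $J\setminus I\subseteq[3]$ now contribute. This condition says both that $J\subseteq I\cup[3]$ and that $[d]\setminus I\subseteq([d]\setminus J)\cup[3]$. So there are at most $(t'+1)^3\binom dt$ such choices of size $t$, where $t'=\min\{t,d-t\}$. Restricted to them, the expectation in the proof of Lemma~\ref{lem:gadget} is at most
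$2\sum_{1\le t\le d/2}(t+1)^{2mp+3}\binom dt^{1-p}$,
which tends to $0$ for every $p>1$. Choose $d$ and $\mat U$ so that the restricted sum is below $\lambda^{-2}$.

The set used for the lower bound in Lemma~\ref{lem:reduction} has $\det(\mat B_S)=1$. The proof of that lemma therefore gives
\[
 \lambda^\alpha\le\sum_{|S|=k}\det((\mat A_L)_S)^p\det(\mat B_S)\le2^{(3p+2)N}\lambda^\alpha.
\]
Take $\mat A=M\mat A_L$, now with $M=(2L^2)^n$. Sets larger than $k$ contribute $0$. Principal minors of $\mat A_L$ are at most $L^{2n}$ by Hadamard's inequality, so sets smaller than $k$ contribute at most $M^{pk}$ in total. The full sum thus lies between $M^{pk}\lambda^\alpha$ and $C^NM^{pk}\lambda^\alpha$, and we conclude as before with $\beta=1/(2d)$.
\end{proof}

\section{Rapid Mixing for Every Exponent up to Two}\label{sec:mix}

Let $\mat A$ be positive definite and $1\le k\le n-1$. The \emph{exchange walk} on $\binom{[n]}k$ stays at its current set $S$ with probability $1/2$. Otherwise it picks $i\in S$ and $j\notin S$ uniformly, and moves to $S'=S-i+j$ with probability $\min\{1,\det(\mat A_{S'})^p/\det(\mat A_S)^p\}$. It is reversible with respect to the size-constrained E-DPP.

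\begin{theorem}\label{thm:mix}
Let $0<p\le2$. The exchange walk has spectral gap at least $n^{-5}$ on every positive definite matrix. Consequently, on rational positive semi-definite matrices, $Z_p(\mat A,k)$ and $Z_p(\mat A)$ admit an FPRAS, and the corresponding E-DPPs can be sampled within total variation distance $\varepsilon$ in time $\poly(|\mat A|,1/\varepsilon)$.
\end{theorem}

The assumption $p\le2$ is used only through Lemma~\ref{lem:bilor}, which says that the stationary weight is the \emph{square} of a bi-Lorentzian function.

\subsection{A Signed Flow between Two Conditional Distributions}
Let $\psi$ be bi-Lorentzian on $\binom{[n]}k$, where $1\le k\le n-1$. Let $\Omega_1$ be the family of $k$-sets that contain $n$, let $\Omega_0$ be the rest, and put $z_b\triangleq\sum_{S\in\Omega_b}\psi(S)^2$. Let $H$ be the bipartite graph that joins each $S\in\Omega_1$ to the sets $S-n+i$ with $i\notin S$. Give its edge $e=\{S,S'\}$ the weight $w(e)\triangleq\psi(S)\psi(S')$. The construction in the next lemma adapts the transport argument of \cite{OAI26}.

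\begin{lemma}\label{lem:flow}
There is a real function $\phi$ on the edges of $H$ such that
\[
 \sum_{e\ni S}\phi(e)=\frac{\psi(S)^2}{z_b}\quad(b\in\{0,1\},\ S\in\Omega_b)
 \qquad\text{and}\qquad
 \sum_e\frac{\phi(e)^2}{w(e)}\le\frac1{z_0z_1}\sum_ew(e).
\]
\end{lemma}
\begin{proof}
We first build a flow on a hypercube from a polynomial with positive coefficients, and then take a limit.

\medskip\noindent\textbf{Step 1: Construction.}
Let $F$ be a multi-affine Lorentzian polynomial of degree $n$ in $x_1,\dots,x_n,y_1,\dots,y_n$ whose $\binom{2n}n$ coefficients are all positive. Put $X_i=\partial/\partial x_i$, $Y_i=\partial/\partial y_i$, and $T_i=X_i+Y_i$. On multi-affine polynomials these operators commute and satisfy $X_i^2=Y_i^2=0$. For an operator $D$ of order $n$, let $\ev D$ denote the number $DF$.

Let $m=n-1$. For $0\le i\le m$ and $\sigma\subseteq[i]$, define
\[
 B_{i,\sigma}=\prod_{j\in\sigma}X_j\prod_{j\in[i]\setminus\sigma}Y_j
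 \qquad\text{and}\qquad R_i=T_{i+1}\cdots T_m.
\]
Put $\zeta_1=\ev{R_0X_n}$, $\zeta_0=\ev{R_0Y_n}$, and $\ell_0=X_n/\zeta_1-Y_n/\zeta_0$. We construct first-order operators $\ell_{i,\sigma}$ that satisfy
\begin{equation}\label{eq:invariant}
 \ev{B_{i,\sigma}R_i\,\ell_{i,\sigma}}=0,
\end{equation}
beginning with $\ell_{0,\emptyset}=\ell_0$. Given $i\in[m]$ and $\sigma\subseteq[i-1]$, abbreviate $D=B_{i-1,\sigma}R_i$ and $\ell=\ell_{i-1,\sigma}$. The operator $D$ has order $n-2$, and \eqref{eq:invariant} says that $\ev{DT_i\ell}=0$. Define
\[
 c_{i,\sigma}=\ev{DX_iY_i}>0,\qquad
 t_{i,\sigma}=\frac{\ev{DX_i\ell}}{c_{i,\sigma}},\qquad
 \ell'=\ell+t_{i,\sigma}(X_i-Y_i).
\]
Then $\ev{DX_i\ell'}=\ev{DY_i\ell'}=0$. Setting $\ell_{i,\sigma}=\ell_{i,\sigma+i}=\ell'$ therefore preserves \eqref{eq:invariant}.

For $i\in[m]$ and $\tau\subseteq[m]-i$, define
\[
 w(\tau,i)=\ev{B_{m,\tau}X_i}=\ev{B_{m,\tau+i}Y_i}
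 \qquad\text{and}\qquad
 \phi(\tau,i)=-t_{i,\tau\cap[i-1]}\,w(\tau,i).
\]
For every $\tau\subseteq[m]$ we have $\ell_{m,\tau}=\ell_0+\sum_{i}t_{i,\tau\cap[i-1]}(X_i-Y_i)$. So \eqref{eq:invariant} at level $m$ reads
\begin{equation}\label{eq:div}
 \sum_{i\in[m]\setminus\tau}\phi(\tau,i)-\sum_{i\in\tau}\phi(\tau-i,i)=\ev{B_{m,\tau}\ell_0}.
\end{equation}

\medskip\noindent\textbf{Step 2: Energy.}
Consider one step of the construction. By Lemma~\ref{lem:lor}, the quadratic form $q\mapsto\ev{Dq^2}$ on first-order operators has at most one positive eigenvalue. It is positive at $T_i$, since $\ev{DT_i^2}=2c_{i,\sigma}$, and $\ell'$ is orthogonal to $T_i$ under this form. Hence $\ev{D\ell'^2}\le0$. As $\ell'$ is also orthogonal to $X_i-Y_i$,
\begin{equation}\label{eq:local}
 \ev{D\ell^2}=\ev{D\ell'^2}-2t_{i,\sigma}^2c_{i,\sigma}\le-2t_{i,\sigma}^2c_{i,\sigma}.
\end{equation}
Moreover, $T_i(X_i-Y_i)=X_i^2-Y_i^2=0$, so $T_i\ell'^2=T_i\ell^2$. By induction on $i$,
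\begin{equation}\label{eq:conserve}
 \sum_{\sigma\subseteq[i]}B_{i,\sigma}\ell_{i,\sigma}^2=T_1\cdots T_i\,\ell_0^2=-\frac2{\zeta_0\zeta_1}T_1\cdots T_i\,X_nY_n.
\end{equation}
The number $c_{i,\sigma}$ is the sum of $w(\tau,i)$ over all $\tau\subseteq[m]-i$ with $\tau\cap[i-1]=\sigma$. Summing \eqref{eq:local} over $\sigma$, and using \eqref{eq:conserve} at level $i-1$, we obtain
\begin{equation}\label{eq:energy}
 \sum_{i,\tau}\frac{\phi(\tau,i)^2}{w(\tau,i)}
 =\sum_{i,\sigma}t_{i,\sigma}^2c_{i,\sigma}
 \le\frac1{\zeta_0\zeta_1}\sum_{i=1}^m\Bigl\langle X_nY_n\prod_{j\in[m]-i}T_j\Bigr\rangle.
\end{equation}

\medskip\noindent\textbf{Step 3: Limit.}
Extend $\psi$ by zero to sets of other sizes. The polynomial
\[
 F_0=\sum_{S,S'}\psi(S)\psi(S')\,x^Sy^{[n]\setminus S'}
\]
is a product of two Lorentzian polynomials. Add $\epsilon\sum_j(x_j+y_j)$ to each of its variables, and let $F_\epsilon$ be the multi-affine part of the result. For $\epsilon>0$, Steps~1 and~2 apply to $F_\epsilon$ by Lemma~\ref{lem:lor}, and $F_\epsilon\to F_0$ as $\epsilon\to0$. Reading off the coefficients of $F_0$, we find the limits
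\[
 \zeta_b\to z_b,\qquad
 w(\tau,i)\to\psi(\tau+n)\psi(\tau+i),\qquad
 \ev{B_{m,\tau}\ell_0}\to\frac{\psi(\tau+n)^2}{z_1}-\frac{\psi(\tau)^2}{z_0},
\]
and
\[
 \Bigl\langle X_nY_n\prod_{j\in[m]-i}T_j\Bigr\rangle\to\sum_{\tau\subseteq[m]-i}\psi(\tau+n)\psi(\tau+i).
\]
By \eqref{eq:energy}, $\phi(\tau,i)^2/w(\tau,i)$ stays bounded. Thus $\phi$ converges along a subsequence, and its limit vanishes unless $|\tau|=k-1$. The pairs $(\tau,i)$ with $|\tau|=k-1$ correspond bijectively to the edges $\{\tau+n,\tau+i\}$ of $H$. In the limit, \eqref{eq:div} for $|\tau|=k-1$ and $|\tau|=k$ gives the required equalities, and \eqref{eq:energy} gives the required inequality.
\end{proof}

\subsection{A Poincar\'e Inequality and Proof of Theorem~\ref{thm:mix}}
Call two $k$-sets \emph{adjacent} if they differ by one exchange, and define
\[
 \calE(g)\triangleq\sum_{\{S,S'\}\text{ adjacent}}\min\{\psi(S),\psi(S')\}^2\,(g(S)-g(S'))^2.
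\]
The weights $\psi(S)\psi(S')$ in Lemma~\ref{lem:flow} can be arbitrarily larger than the weights in $\calE$. We overcome this by rerouting the flow through heavy sets.

\begin{lemma}\label{lem:poincare}
Let $\psi$ be bi-Lorentzian on $\binom{[n]}k$, let $z=\sum_S\psi(S)^2$, and let $\mu=\psi^2/z$. Then $z\Var_\mu(g)\le2n^3\calE(g)$ for every function $g$.
\end{lemma}
\begin{proof}
We use induction on $n$; the cases $k=0$ and $k=n$ are trivial. Let $\Delta=\E_\mu[g\mid\Omega_1]-\E_\mu[g\mid\Omega_0]$. The law of total variance gives
\[
 z\Var_\mu(g)=z_0\Var_\mu(g\mid\Omega_0)+z_1\Var_\mu(g\mid\Omega_1)+\frac{z_0z_1}z\Delta^2.
\]
By induction, the first two terms sum to at most $2(n-1)^3\calE(g)$. It suffices to bound the last term by $2n^2\calE(g)$.

Let $\Gamma(S)$ consist of $S$ and its neighbors in $H$. If $S\in\Omega_1$, these are the $k$-sets that contain $S-n$. If $S\in\Omega_0$, they are the $k$-subsets of $S+n$. Hence $|\Gamma(S)|\le n$, any two members of $\Gamma(S)$ are adjacent, and each adjacent pair lies in $\Gamma(S)$ for at most two sets $S$.

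Let $S^*$ maximize $\psi$ over $\Gamma(S)$, and let $e^*$ maximize $\psi$ over the two endpoints of an edge $e$. With $\phi$ from Lemma~\ref{lem:flow},
\[
 \Delta=\sum_{b\in\{0,1\}}(-1)^{1-b}\sum_{S\in\Omega_b}
 \Bigl[\frac{\psi(S)^2}{z_b}\bigl(g(S)-g(S^*)\bigr)+\sum_{e\ni S}\phi(e)\bigl(g(S^*)-g(e^*)\bigr)\Bigr].
\]
Indeed, $g(S^*)$ cancels within each bracket, and $g(e^*)$ cancels between the two endpoints of $e$. The Cauchy--Schwarz inequality gives $\Delta^2\le\Sigma_1\Sigma_2$, where
\begin{align*}
 \Sigma_1&=\frac1{z_0}+\frac1{z_1}+2\sum_e\frac{\phi(e)^2}{w(e)},\\
 \Sigma_2&=\sum_S\Bigl[\psi(S)^2\bigl(g(S)-g(S^*)\bigr)^2+\sum_{e\ni S}w(e)\bigl(g(e^*)-g(S^*)\bigr)^2\Bigr].
\end{align*}
Since $2\psi(S)\psi(S')\le\psi(S)^2+\psi(S')^2$ and $H$ has maximum degree at most $n-1$, we have $2\sum_ew(e)\le(n-1)z$. Lemma~\ref{lem:flow} then gives $\Sigma_1\le nz/(z_0z_1)$.

The bracket of $S$ in $\Sigma_2$ has at most $n$ terms. Since $w(e)\le\psi(e^*)^2$, each is at most $\psi(S')^2(g(S')-g(S^*))^2$ for some $S'\in\Gamma(S)$. As $\psi(S')\le\psi(S^*)$, this is either zero or the term of $\calE(g)$ for a pair inside $\Gamma(S)$. Hence $\Sigma_2\le2n\calE(g)$, and $\frac{z_0z_1}z\Delta^2\le2n^2\calE(g)$ as required.
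\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Apply Lemma~\ref{lem:poincare} to $\psi(S)=\det(\mat A_S)^{p/2}$. For adjacent sets, the exchange walk has
\[
 \mu(S)\mat K(S,S')=\frac{\min\{\psi(S),\psi(S')\}^2}{2k(n-k)z}.
\]
Its spectral gap is therefore at least $1/(4n^3k(n-k))\ge n^{-5}$.

The remaining steps are standard. If $\mat A$ is rational and positive definite, then $|\ln\det(\mat A_S)|\le\poly(|\mat A|)$ for all $S$. So the walk reaches distance $\varepsilon$ from any start in $\poly(|\mat A|,\ln(1/\varepsilon))$ steps. The same holds after conditioning on the membership of any elements. The reduction from counting to sampling \cite{JVV86} now gives an FPRAS for $Z_p(\mat A,k)$: fix the elements one at a time to their empirically more frequent status, and divide the weight of the final set by the product of the estimated conditional probabilities.

If $\mat A$ has rank less than $k$, then $Z_p(\mat A,k)=0$. If it is singular of rank at least $k$, then $Z_p(\mat A,k)\ge2^{-\poly(|\mat A|)}$. In that case replace $\mat A$ by $\mat A+\eta\mat I$ with $\ln(1/\eta)=\poly(|\mat A|,\ln(1/\varepsilon))$. This decreases no weight and increases the total by a factor of at most $1+\varepsilon$, so the distribution moves by at most $\varepsilon$. Without the size constraint, we add the estimates over all $k$, and we sample by first drawing $k$ in proportion to them.
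\end{proof}

The gadget of Section~\ref{sec:hard} shows, with no complexity assumption, that the walk fails beyond $p=2$.

\begin{observation}\label{obs:slow}
For $p>2$ and even $k$, there is a positive definite matrix of order $2k$ on which the exchange walk has spectral gap at most $2^{-(p-2)k}k^{O(1)}$.
\end{observation}
\begin{proof}
Take the Gram matrix of $[\,\mat I\ \ \mat U\,]$ with $d=k$. By Lemma~\ref{lem:moment}, we can choose $\mat U$ so that the sets \eqref{eq:choice} with $t=k/2$ have total weight $\omega\le2^{-(p-2)k}k^{O(1)}$. The families $\{t<k/2\}$ and $\{t>k/2\}$ each have weight at least $1$, and one step changes $t$ by at most $1$. The indicator function of the lighter family shows that the gap is at most $2\omega$. Adding a sufficiently small multiple of $\mat I$ changes this bound arbitrarily little.
\end{proof}

\section{An FPT Approximation Scheme above the Threshold}\label{sec:fpt}

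\begin{theorem}\label{thm:fpt}
Let $p>2$, and let $\mat A$ be a rational positive semi-definite matrix of rank at least $k$. In randomized time $\rme^{(p-2)k}\poly(|\mat A|,1/\varepsilon)$, we can compute a $(1+\varepsilon)$-approximation of $Z_p(\mat A,k)$ and sample the size-constrained E-DPP within total variation distance $\varepsilon$. In randomized polynomial time, we can compute an $O(\rme^{(p-2)k})$-approximation.
\end{theorem}

We use rejection sampling from an E-DPP of exponent $2$, after a diagonal scaling found by convex programming.

\subsection{Choosing the Proposal Distribution}
As in the proof of Theorem~\ref{thm:mix}, we may assume that $\mat A$ is positive definite and $1\le k\le n-1$. All sets $S$ in this section have size $k$. Write $s=p-2$, $Z=Z_p(\mat A,k)$, and $a(S)=\ln\det(\mat A_S)$, and let $\Lambda=\poly(|\mat A|)$ bound every $|a(S)|$. The polynomial $P(u)=\sum_S\det(\mat A_S)u^S$ is log-concave by Lemma~\ref{lem:bilor}. Products, quotients, and exponentials of vectors are taken entrywise. For $y\in\R^n$, define
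\[
 f(y)=\ln\sum_S\rme^{2a(S)+sy(S)},\qquad
 c(y)=\max_{u\ge0,\ \sum_iu_i=k}\ln P(u\,\rme^{-y}),\qquad
 \Phi=f+sc.
\]
Both $f$ and $c$ are convex, the latter as a maximum of convex functions.

Let $\nu_y(S)=\rme^{2a(S)+sy(S)-f(y)}$. This is the E-DPP of exponent $2$ for $\mat D\mat A\mat D$, where $\mat D=\diag(\rme^{sy/4})$, so Theorem~\ref{thm:mix} applies to it. Taking $u=\mat 1_S$ shows that $a(S)-y(S)\le c(y)$. We may therefore accept a sample $S\sim\nu_y$ with probability $\rme^{s(a(S)-y(S)-c(y))}$. Since
\begin{equation}\label{eq:accept}
 \nu_y(S)\,\rme^{s(a(S)-y(S)-c(y))}=\det(\mat A_S)^p\,\rme^{-\Phi(y)},
\end{equation}
an accepted sample has the desired distribution, and the acceptance probability is $Z\rme^{-\Phi(y)}$.

\begin{lemma}\label{lem:scaling}
The function $\Phi$ attains its minimum over $\R^n$ in $[0,R]^n$, where $R=(2p\Lambda+n+sk)/s$. Moreover, $\min\Phi\le\ln Z+sk$.
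\end{lemma}
\begin{proof}
Adding $t$ to every coordinate of $y$ increases $f$ by $stk$ and decreases $c$ by $tk$, so it leaves $\Phi$ unchanged. We have $f(y)\ge-2\Lambda+s\max_Sy(S)$ and $c(y)\ge-\Lambda-\min_Sy(S)$. Since $1\le k\le n-1$, it follows that
\[
 \Phi(y)\ge-p\Lambda+s\bigl(\max_iy_i-\min_iy_i\bigr).
\]
Also $P(u)\le\rme^\Lambda\prod_i(1+u_i)$, which gives $\Phi(0)\le p\Lambda+n+sk$. These facts prove the first claim.

Now shift a minimizer $y^*$ so that $c(y^*)=0$. Let $\nu=\nu_{y^*}$ and $x=\E_\nu\mat 1_S$, so that $\nabla f(y^*)=sx$. If $c(y)\le0$, then $c\le0$ on the segment from $y^*$ to $y$, and so $f\ge\Phi\ge f(y^*)$ on that segment. Differentiating at $y^*$ gives
\begin{equation}\label{eq:firstorder}
 x^\top y^*\le x^\top y\qquad\text{whenever } c(y)\le0.
\end{equation}

Because $\nu$ has full support, $x$ lies in the relative interior of the convex hull of the vectors $\mat 1_S$. Every such point is a mean of the exponential family with base weights $\det(\mat A_S)$ \cite[Theorem~3.3]{WJ08}. That is, for some $w\in\R_{>0}^n$ the distribution $\pi(S)=\det(\mat A_S)w^S/P(w)$ has $\E_\pi\mat 1_S=x$. Define
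\[
 y_i=\ln\frac{x_i}{w_i}+\frac1k\ln P(w).
\]
The gradient of the concave function $\ln P$ at $w$ is $x/w$. Hence, for every $u\ge0$ with $\sum_iu_i=k$,
\[
 \ln P(u\,\rme^{-y})=\ln P(uw/x)-\ln P(w)\le\sum_i(u_i-x_i)=0.
\]
So $c(y)\le0$. By subadditivity of entropy and the inequality $-(1-t)\ln(1-t)\le t$, the entropy of $\pi$ satisfies $\mathrm{H}(\pi)\le k-\sum_ix_i\ln x_i$. Therefore
\[
 x^\top y=\sum_ix_i\ln x_i+\mathrm{H}(\pi)+\E_\pi a\le k+\E_\pi a.
\]
The function $\ln(\nu(S)/\pi(S))$ equals $a(S)$ plus an affine function of $\mat 1_S$, and $\nu$ and $\pi$ have the same marginals. Thus
\[
 \E_\nu a-\E_\pi a=\mathrm{KL}(\nu\,\|\,\pi)+\mathrm{KL}(\pi\,\|\,\nu)\ge0.
\]
Combining the last two displays with \eqref{eq:firstorder} gives $x^\top y^*\le k+\E_\nu a$. By \eqref{eq:accept} and Jensen's inequality,
\[
 Z\rme^{-\Phi(y^*)}=\E_\nu\,\rme^{s(a(S)-y^*(S))}\ge\rme^{-sk}.\qedhere
\]
\end{proof}

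\subsection{Computing the Scaling and Proof of Theorem~\ref{thm:fpt}}

\begin{lemma}\label{lem:opt}
Let $\xi\in(0,1)$. In time $\poly(|\mat A|,1/\xi)$ we can evaluate $c$ within additive error $\xi$ at any point of $[0,R]^n$. In randomized time of the same order, we can find $y\in[0,R]^n$ such that $\Phi(y)\le\min\Phi+1$ with probability $1-O(\xi)$.
\end{lemma}
\begin{proof}
The value $P(u)$ is the coefficient of $t^k$ in $\det(\mat I+t\diag(u)\mat A)$, so $P$ and its gradient can be computed in polynomial time. The concave function $u\mapsto\ln P(u\,\rme^{-y})$ has $i$th partial derivative in $[0,1/u_i]$. Replacing each $u_i$ by $(1-\eta)u_i+\eta k/n$ lowers it by at most $k\ln\frac1{1-\eta}$, which is at most $\xi/2$ for $\eta=\xi/(4k)$. We may therefore maximize over the part of the simplex where all $u_i\ge\xi/(4n)$. There the gradient is polynomially bounded, and projected gradient ascent finds a point $\hat u$ whose value is at least $c(y)-\xi$.

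Let $-\hat x$ be the gradient at $y$ of the convex function $y'\mapsto\ln P(\hat u\,\rme^{-y'})$. Then $\hat x\in[0,1]^n$, and $c(y')\ge c(y)-\xi-\hat x^\top(y'-y)$ for all $y'$. Draw $S\sim\nu_y$ and put $v=s(\mat 1_S-\hat x)$. We have $\|v\|\le s\sqrt n$, and
\[
 \Phi(y)-\Phi(y')\le(\E v)^\top(y-y')+s\xi\qquad\text{for all } y'.
\]
Run $T$ steps of projected stochastic subgradient descent on $[0,R]^n$ with these vectors and step size $R/(s\sqrt T)$. By the usual telescoping bound \cite{NJLS09}, the average iterate $\bar y$ satisfies
\[
 \E[\Phi(\bar y)-\min\Phi]\le\frac{sRn}{\sqrt T}+s\xi.
\]
Take $T=\lceil(Rn/\xi)^2\rceil$ and apply Markov's inequality. Drawing each $S$ by the exchange walk with error $\xi/T$ adds at most $\xi$ to the failure probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fpt}]
Use Lemma~\ref{lem:opt}, with $\xi$ a small constant multiple of $\varepsilon$, to find $y$ and a number $\hat c\in[c(y),c(y)+1/s]$. Perform rejection sampling with $\hat c$ in place of $c(y)$. By \eqref{eq:accept} and Lemma~\ref{lem:scaling}, accepted samples have the desired distribution, and the acceptance probability is
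\[
 q=Z\rme^{-f(y)-s\hat c}\in[\rme^{-sk-2},1].
\]
Theorem~\ref{thm:mix} approximates $\rme^{f(y)}$ in polynomial time, which already gives an $O(\rme^{sk})$-approximation of $Z$. With $O(\rme^{sk}\varepsilon^{-2})$ trials, we obtain an accepted sample with probability at least $1-\varepsilon/4$, and an estimate of $q$ within relative error $\varepsilon/10$ with probability at least $0.9$. The latter gives a $(1+\varepsilon)$-approximation of $Z=q\,\rme^{f(y)+s\hat c}$. Each proposal must be drawn within distance $O(\varepsilon^3\rme^{-sk})$ of $\nu_y$. This takes polynomial time, because the mixing time is logarithmic in the inverse error.
\end{proof}

\section{Open Problems}
Three quantitative questions remain. First, for fixed $p<2$, does the walk that drops a random element and resamples its replacement have a spectral gap that is inverse-polynomial in $k$ alone? Second, for $p>2$ the best polynomial-time approximation factor for $Z_p(\mat A,k)$ lies between $2^{\beta(p)k}$ and $O(\rme^{(p-2)k})$, assuming $\NP\neq\RP$. Our $\beta(p)$ decays very quickly as $p\downarrow2$; what is the true rate? Third, is there a deterministic fully polynomial-time approximation scheme for $1<p\le2$?

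\begin{thebibliography}{ALOV19}\small

\bibitem[AK00]{AK00} P.~Alimonti and V.~Kann. Some APX-completeness results for cubic graphs. \emph{Theor. Comput. Sci.} 237, 2000.

\bibitem[ALOV19]{ALOV19} N.~Anari, K.~Liu, S.~Oveis Gharan, and C.~Vinzant. Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid. \emph{STOC}, 2019. arXiv:1811.01816.

\bibitem[AO17]{AO17} N.~Anari and S.~Oveis Gharan. A generalization of permanent inequalities and applications in counting and optimization. \emph{STOC}, 2017.

\bibitem[AOR16]{AOR16} N.~Anari, S.~Oveis Gharan, and A.~Rezaei. Monte Carlo Markov chain algorithms for sampling strongly Rayleigh distributions and determinantal point processes. \emph{COLT}, 2016.

\bibitem[AOV21]{AOV21} N.~Anari, S.~Oveis Gharan, and C.~Vinzant. Log-concave polynomials, I: Entropy and a deterministic approximation algorithm for counting bases of matroids. \emph{Duke Math. J.} 170, 2021.

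\bibitem[BBL09]{BBL09} J.~Borcea, P.~Br\"and\'en, and T.~M. Liggett. Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.} 22, 2009.

\bibitem[BF99]{BF99} P.~Berman and T.~Fujito. On approximation properties of the independent set problem for low degree graphs. \emph{Theory Comput. Syst.} 32, 1999.

\bibitem[BH20]{BH20} P.~Br\"and\'en and J.~Huh. Lorentzian polynomials. \emph{Ann. of Math.} 192, 2020.

\bibitem[BLSX26]{BLSX26} N.~Bansal, W.~Li, M.~Singh, and Y.~Xu. Iterative rounding for determinant maximization and real stable polynomials. arXiv:2612.11506, 2026.

\bibitem[CL26]{CL26} X.~Chen and K.~Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724, 2026.

\bibitem[\c{C}M13]{CM13} A.~\c{C}ivril and M.~Magdon-Ismail. Exponential inapproximability of selecting a maximum volume sub-matrix. \emph{Algorithmica} 65, 2013.

\bibitem[DFJ02]{DFJ02} M.~Dyer, A.~Frieze, and M.~Jerrum. On counting independent sets in sparse graphs. \emph{SIAM J. Comput.} 31, 2002.

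\bibitem[FM92]{FM92} T.~Feder and M.~Mihail. Balanced matroids. \emph{STOC}, 1992.

\bibitem[Gur05]{Gur05} L.~Gurvits. On the complexity of mixed discriminants and related problems. \emph{MFCS}, 2005.

\bibitem[JVV86]{JVV86} M.~Jerrum, L.~Valiant, and V.~Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theor. Comput. Sci.} 43, 1986.

\bibitem[KT12]{KT12} A.~Kulesza and B.~Taskar. Determinantal point processes for machine learning. \emph{Found. Trends Mach. Learn.} 5, 2012.

\bibitem[LP17]{LP17} D.~A. Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}, 2nd ed. AMS, 2017.

\bibitem[LV99]{LV99} M.~Luby and E.~Vigoda. Fast convergence of the Glauber dynamics for sampling independent sets. \emph{Random Struct. Algorithms} 15, 1999.

\bibitem[MSJ18]{MSJ18} Z.~Mariet, S.~Sra, and S.~Jegelka. Exponentiated strongly Rayleigh distributions. \emph{NeurIPS}, 2018.

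\bibitem[Nik15]{Nik15} A.~Nikolov. Randomized rounding for the largest simplex problem. \emph{STOC}, 2015.

\bibitem[NJLS09]{NJLS09} A.~Nemirovski, A.~Juditsky, G.~Lan, and A.~Shapiro. Robust stochastic approximation approach to stochastic programming. \emph{SIAM J. Optim.} 19, 2009.

\bibitem[NRR24]{NRR24} M.~N. Najafi, A.~Ramezanpour, and M.~A. Rajabpour. A field theory representation of sum of powers of principal minors and physical applications. arXiv:2403.09874, 2024.

\bibitem[NS16]{NS16} A.~Nikolov and M.~Singh. Maximizing determinants under partition constraints. \emph{STOC}, 2016.

\bibitem[Ohs22a]{Ohs22a} N.~Ohsaka. Some inapproximability results of MAP inference and exponentiated determinantal point processes. \emph{J. Artif. Intell. Res.} 73, 2022. arXiv:2109.00727.

\bibitem[Ohs22b]{Ohs22b} N.~Ohsaka. On the parameterized intractability of determinant maximization. \emph{ISAAC}, 2022. arXiv:2209.12519.

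\bibitem[OM20]{OM20} N.~Ohsaka and T.~Matsuoka. On the (in)tractability of computing normalizing constants for the product of determinantal point processes. \emph{ICML}, 2020.

\bibitem[Ope26]{OAI26} OpenAI. Approximate counting of common bases of two matroids. Preprint, September 2026. \texttt{github.com/openai/math}.

\bibitem[Sly10]{Sly10} A.~Sly. Computational transition at the uniqueness threshold. \emph{FOCS}, 2010.

\bibitem[Wei06]{Wei06} D.~Weitz. Counting independent sets up to the tree threshold. \emph{STOC}, 2006.

\bibitem[WJ08]{WJ08} M.~J. Wainwright and M.~I. Jordan. Graphical models, exponential families, and variational inference. \emph{Found. Trends Mach. Learn.} 1, 2008.

\end{thebibliography}
\end{document}
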